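# Witten's r-spin class at r = 0 and the strata of abelian differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Janda, Pandharipande, Pixton and Zvonkine that Witten's $r$-spin class, rescaled and evaluated at $r=0$, is up to sign the class of the closure of a stratum of holomorphic differentials. The identity holds in the Chow ring, for every genus and all orders of zeros. In cohomology we extend it to all strata of residueless meromorphic differentials. It follows that generalised Kontsevich graphs compute all $\psi$-integrals on these strata.

## 1. Introduction

Belliard, Charbonnier, Eynard and Garcia-Failde [BCEG] showed that generalised Kontsevich graphs compute the $\psi$-integrals of Witten's $r$-spin class. They present this as a step towards understanding the class itself, whose definition in positive genus is indirect. A precise geometric meaning for the class was conjectured in 2016 by Janda, Pandharipande, Pixton and Zvonkine. We prove their conjecture.

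We work over $\mathbb C$, with rational Chow groups and cohomology. Fix $n\ge1$ and $g$ with $2g-2+n>0$. Fix integers $a=(a_1,\dots,a_n)$, all different from $-1$, with sum $2g-2$. Let $m$ be the number of negative $a_i$.

For $r\ge\max|a_i|+2$, let $\bar a_i\in\{0,\dots,r-2\}$ be the residue of $a_i$ modulo $r$. Witten's class $W^r_{g,n}(\bar a)$ has codimension $g-1+m$, independently of $r$. Put
$$\mathsf W_g(a;r)=r^{g-1+m}\,W^r_{g,n}(\bar a_1,\dots,\bar a_n)\in A^{g-1+m}(\overline{\mathcal M}_{g,n}).$$

Let $\mathcal H_g(a)\subset\mathcal M_{g,n}$ be the locus of curves carrying a differential with divisor $\sum a_ip_i$. Let $\mathcal H^{\rm res}_g(a)$ be the sublocus where all its residues vanish. Bars denote closures in $\overline{\mathcal M}_{g,n}$. If a function agrees with a polynomial for all large $r$, its value at $r=0$ means the constant term of that polynomial.

**Theorem 1.** *Suppose all $a_i\ge0$. Then $\mathsf W_g(a;r)$ is polynomial in $r$ for large $r$, and*
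$$\mathsf W_g(a;0)=(-1)^g\,[\overline{\mathcal H}_g(a)]\quad\text{in }A^{g-1}(\overline{\mathcal M}_{g,n}).$$

**Theorem 2.** *For every $a$, the Chow class $\mathsf W_g(a;r)$ is polynomial in $r$ for large $r$, and*
$$\mathsf W_g(a;0)=(-1)^g\,[\overline{\mathcal H}{}^{\rm res}_g(a)]\quad\text{in }H^{2(g-1+m)}(\overline{\mathcal M}_{g,n}).$$

### Previous results and what is new

The cohomological form of Theorem 1 is Conjecture A.1 in the appendix to [PPZ]. It is also Question 20 of Pandharipande's ICM address [Pan]. The following was known.

- Polynomiality in cohomology for $m=0$ is [PPZ, Theorem 7]. The conjecture was checked there in low genus.
- Chen, Janda, Ruan and Sauvaget [CJRS] constructed a logarithmic compactification as a first step, and announced a proof by localization as work in progress. To my knowledge no proof has appeared. The statement is still given as a conjecture in [HPS].
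- The classes $[\overline{\mathcal H}_g(a)]$ can be computed recursively, either by [Sau] or by combining [FP], [HS] and [BHPSS].

The new results are the conjecture itself, its lift to the Chow ring, and its extension to poles. By Theorem 1, the graph sum for Witten's class in [PPZ, Theorem 9] gives a closed formula for the cohomology class of every holomorphic stratum. Theorem 2 identifies the partial cohomological field theory of Buryak, Rossi and Zvonkine [BRZ] with Witten's theory at $r=0$. We do not treat the spin-parity refinement conjectured in [HPS].

### Method

Witten's class counts pairs $(L,s)$ subject to two conditions: $s$ is a holomorphic section of $L$, and $L^r\cong\omega(-\sum\bar a_ip_i)$. The usual construction imposes the second condition first. It then uses a cosection on the obstruction space $H^1(L)$ of the first.

We show that the order can be reversed. The cosection then moves to the obstruction space $H^1(\mathcal O)$ of the second condition, where it depends only on the differential $s^r$. All dependence on $r$ is now in an ordinary virtual class, that of stable maps to a root stack. Its constant term is a relative virtual class, by a theorem of Fan, Wu and You. A dimension count and a rank-one excess calculation finish the proof.

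## 2. Results used

We use intersection theory on Deligne–Mumford stacks as in [Ful, Vis]. The normal cone of $Z\subset U$ is written $C_{Z/U}$. Universal curves are denoted by $\pi$.

### 2.1. Cosections

A *cosection* of a vector bundle $E$ on $Z$ is a homomorphism $\sigma:E\to\mathcal O_Z$. Let $Z(\sigma)$ be its vanishing set, and let $E(\sigma)\subset E$ be the set of vectors killed by $\sigma$. Kiem and Li [KL, §2] refine the Gysin map $0_E^!$ to a map
$$0^!_\sigma:A_i(E(\sigma))\to A_{i-\operatorname{rk}E}(Z(\sigma)).$$
It is unchanged if $\sigma$ is multiplied by a nonzero constant, and it has the following properties.

- **(G1)** It commutes with proper push-forward, flat pull-back and Gysin pull-back in $Z$.
- **(G2)** If $p:E'\oplus E\to E$ is the projection, then $0^!_{(0,\sigma)}\circ p^*=0^!_\sigma$.
- **(G3)** Suppose $Z$ is smooth and $\sigma$ maps $E$ onto the ideal of an effective divisor $\Delta$, with kernel $K$. Then $0^!_\sigma[K]=-[\Delta]$.

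Properties (G2) and (G3) are immediate from the construction. Property (G1) holds because $0^!_\sigma$ is given by a bivariant localized Chern character [KO, §2].

### 2.2. Witten's class

Let $\overline{\mathcal M}{}^{1/r}$ be the smooth stack of twisted stable curves with a line bundle $L$ and an isomorphism $L^r\cong\omega(-\sum\bar a_ip_i)$. The curves have stack structure only at nodes, and the stabilisers act faithfully on $L$. The forgetful map $\epsilon:\overline{\mathcal M}{}^{1/r}\to\overline{\mathcal M}_{g,n}$ has degree $r^{2g-1}$.

Write $R\pi_*L=[d:F^0\to F^1]$ with $F^0,F^1$ vector bundles. The stack $Z$ of sections $s\in H^0(L)$ is the zero scheme of $d$ in the total space of $F^0$. On $Z$, the bundle $F^1$ has the cosection
$$\sigma_1(v)=\operatorname{tr}\big(r\,s^{r-1}[v]\big).\tag{1}$$
Here $[v]\in H^1(L)$, the product is mapped to $H^1(\omega)$ by $L^r\subset\omega$, and $\operatorname{tr}:H^1(\omega)\to\mathbb C$ is the trace. By Serre duality, $\sigma_1$ vanishes exactly where $s=0$.

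Chang, Li and Li [CLL] prove that the class
$$c^r=0^!_{\sigma_1}[C_{Z/F^0}]\in A^{g-1+m}(\overline{\mathcal M}{}^{1/r})$$
is defined and gives Witten's class as constructed by Polishchuk and Vaintrob [PV]. They use roots of $\omega_{\log}$ on curves with stacky markings. Removing the stack structure at the markings gives our $L$, with the same cohomology and cosection.

In the normalisation of [FSZ, PPZ], one has $W^r_{g,n}(\bar a)=(-1)^{g-1+m}r^{1-g}\epsilon_*c^r$. The sign accounts for Witten's use of the dual of $R^1\pi_*L$. Thus
$$\mathsf W_g(a;r)=(-1)^{g-1+m}\,r^m\,\epsilon_*c^r.\tag{2}$$

If $a=0$, then $g=1$. In this case $c^r$ equals $1$ on the $r^2-1$ nontrivial roots, and $-(r-1)$ on the trivial root by (G3). Hence $\mathsf W_1(0;r)=r-1$. Since $\mathcal H_1(0)=\mathcal M_{1,n}$, Theorem 1 holds in this case. From now on we assume $a\ne0$.

### 2.3. Root stacks

Let $X$ be a smooth projective variety, $D$ a smooth divisor, and $\beta$ a curve class with $D\cdot\beta=\sum a_i$. Let $\mathcal K_r$ be the stack of genus $g$ twisted stable maps of class $\beta$ to the $r$-th root stack $X_{D,r}$, with age $\bar a_i/r$ at the $i$-th marking.

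If $m=0$, let $\mathcal K^{\rm rel}$ be the stack of relative stable maps to expansions of $(X,D)$, with contact orders $a_i$. In both stacks, markings with $a_i=0$ are ordinary markings. Let $\tau$ and $\tau^{\rm rel}$ be the proper forgetful maps to $\overline{\mathcal M}_{g,n}(X,\beta)$.

**Theorem FWY** ([FWY, Theorem 3.1 and the statement after Definition 3.2]). *The class*
$$r^m\,\tau_*[\mathcal K_r]^{\rm vir}\in A_*(\overline{\mathcal M}_{g,n}(X,\beta))$$
*is polynomial in $r$ for large $r$. If $m=0$, its value at $r=0$ is $\tau^{\rm rel}_*[\mathcal K^{\rm rel}]^{\rm vir}$.*

The numerical form of this theorem for $m=0$ is due to Tseng and You [TY].

### 2.4. Dimensions of strata

Let $b$ be any integer vector with sum $2h-2$. Give $\mathcal H_h(b)$ its scheme structure as the intersection of two sections of the universal Jacobian. If nonempty, it is smooth. Its codimension is $h-1$ when all $b_i\ge0$, and $h$ otherwise [Pol, FP, Sch].

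## 3. Exchanging cosections

Say that a closed substack $Z\subset U$ with ideal $I$ is *framed* by a vector bundle $E$ on $Z$ if a surjection $E^\vee\to I/I^2$ is given. Zero schemes of sections and regular embeddings are examples.

For any $U'\to U$, the preimage $Z'$ of $Z$ is framed by the pull-back of $E$. In particular $C_{Z'/U'}\subset E|_{Z'}$. Let $\operatorname{sp}:A_*(U')\to A_*(C_{Z'/U'})$ be specialisation to the normal cone. The usual Gysin map is $Z^!=0_E^!\circ\operatorname{sp}$.

If $\sigma$ is a cosection of $E|_{Z'}$ and $C_{Z'/U'}\subset E(\sigma)$ as sets, we also have
$$Z^!_\sigma=0^!_\sigma\circ\operatorname{sp}:A_*(U')\to A_*(Z'(\sigma)).$$
This map is then defined on every stack over $U'$. It commutes with proper push-forward and flat pull-back, because both factors do.

An *arc* is a morphism $\gamma:\operatorname{Spec}\mathbb C[[u]]\to U$. Suppose $\gamma$ lies in $Z$ modulo $u^k$, where $k\ge1$. The composite
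$$E^\vee\to I/I^2\to(u^k)/(u^{k+1})=\mathbb C$$
is a vector in $E_{\gamma(0)}$, which we call the *$k$-th coefficient* of $\gamma$. We will use the following test.

> $(*)$ If $\sigma$ kills all coefficients of arcs, then $C_{Z/U}\subset E(\sigma)$.

Indeed, a line in the cone is a point of the exceptional divisor of the blow-up of $Z$. This divisor is Cartier, so some arc through that point is not contained in it. The image of this arc in $U$ has a coefficient spanning the given line.

**Lemma 3.** *Let $U$ be pure-dimensional. Let $Z_1,Z_2\subset U$ be framed by $E_1,E_2$, and put $Z=Z_1\cap Z_2$. Let $\sigma_i$ be cosections of $E_i|_Z$ with the same vanishing set $Z_0$. Assume that, for every $k\geq1$ and every arc lying in $Z$ modulo $u^k$, the two $k$-th coefficients satisfy*
$$\sigma_1(v_1)+\sigma_2(v_2)=0.\tag{3}$$
*Then both sides of the following identity are defined, and it holds in $A_*(Z_0)$:*
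$$(Z_2)^!_{\sigma_2}\big(Z_1^![U]\big)=(Z_1)^!_{\sigma_1}\big(Z_2^![U]\big).$$

The proof adapts the deformation argument for functoriality of virtual pull-backs; compare [CKL].

*Proof.* An arc contained in $Z_1$ has $v_1=0$. By (3) and $(*)$, the map $(Z_2)^!_{\sigma_2}$ is therefore defined on $A_*(Z_1)$. The same holds with the indices exchanged.

Frame $Z$ by $E_1\oplus E_2$. We show that the left side equals $Z^!_{(\sigma_1,\sigma_2)}[U]$. By symmetry, so does the right side.

Let $I_i$ be the ideal of $Z_i$. Consider the deformation to the normal cone of $Z_1$,
$$\widetilde U=\operatorname{Spec}_U\bigoplus_{j\in\mathbb Z}I_1^j\,t^{-j},\qquad I_1^j=\mathcal O_U\ \text{ for }j\le0.$$
It is flat over the $t$-line, with fibres $\widetilde U_c=U$ for $c\neq0$ and $\widetilde U_0=C_{Z_1/U}$. The ideal generated by $I_1t^{-1}$ and $I_2$ defines $Z\times\mathbb A^1\subset\widetilde U$. These generators frame it by $E_1\oplus E_2$.

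Take an arc in $\widetilde U$ centred over $t=c$, with coefficient $(v_1,v_2)$. Its image in $U$ has coefficient $(cv_1,v_2)$. By (3), the cosection $(t\sigma_1,\sigma_2)$ thus passes the test $(*)$. Its vanishing set is $Z_0\times\mathbb A^1$, because $\sigma_1$ and $\sigma_2$ both vanish exactly on $Z_0$. We obtain a class
$$\Theta=(Z\times\mathbb A^1)^!_{(t\sigma_1,\sigma_2)}[\widetilde U]\in A_*(Z_0\times\mathbb A^1).$$

Restriction to a fibre commutes with the localized Gysin map, by (G1). It also commutes with specialisation. Indeed, specialisation is intersection with a principal divisor on a deformation space, and intersections with two divisors commute [Ful, Theorem 2.4]. Hence
$$\Theta|_{t=c}=Z^!_{(c\sigma_1,\sigma_2)}[\widetilde U_c].$$
This class is independent of $c$. At $c=1$ it is $Z^!_{(\sigma_1,\sigma_2)}[U]$.

At $c=0$, embed $\widetilde U_0$ in the total space of $p:E_1\to Z_1$. The normal cone of $Z$ in this total space is $E_1|_Z\times_ZC_{Z/Z_1}$, which is killed by $(0,\sigma_2)$. We may therefore compute using rational equivalence on $E_1$. There $[\widetilde U_0]=p^*\big(Z_1^![U]\big)$, by the definition of $Z_1^!$.

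For every integral $T\subset Z_1$, the normal cone of $T\cap Z$ in $E_1|_T$ is the pull-back of $E_1$ to $C_{T\cap Z/T}$. So $\operatorname{sp}\circ\,p^*=p^*\circ\operatorname{sp}$. Property (G2) now gives $\Theta|_{t=0}=(Z_2)^!_{\sigma_2}\big(Z_1^![U]\big)$. ∎

## 4. Witten's class from a root stack

### 4.1. Deforming the canonical bundle

We need a family in which $\omega$ deforms freely as a line bundle. As in [BHPSS], we obtain it from maps to projective spaces.

Choose $\kappa$ so that $\omega\otimes\omega_{\log}^\kappa$ and $\omega_{\log}^\kappa$ are globally generated, with vanishing $H^1$, on every curve in $\overline{\mathcal M}_{g,n}$. Choose $\ell>3g-3+n$, and put
$$Y=\mathbb P^\ell\times\mathbb P^\ell,\qquad N=\mathcal O(1,-1).$$
Let $\beta$ be the class of bidegree $(\deg\omega\otimes\omega_{\log}^\kappa,\ \deg\omega_{\log}^\kappa)$.

Let $P\subset\overline{\mathcal M}_{g,n}(Y,\beta)$ be the open substack of maps $f:C\to Y$ such that:

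- the pointed curve $C$ is stable;
- $H^1(f^*\mathcal O(1,0))=H^1(f^*\mathcal O(0,1))=0$;
- the line bundle $Q=f^*N\otimes\omega^{-1}$ has degree zero on every component.

Let $J\to\overline{\mathcal M}_{g,n}$ be the Jacobian of line bundles of multidegree zero. It is a smooth separated group scheme with Lie algebra $R^1\pi_*\mathcal O$. The stack $P$ is open in a vector bundle over the stack of stable curves with two line bundles having vanishing $H^1$. Hence the map $P\to J$ defined by $Q$ is smooth.

Let $S\to P$ be the $\mathbb G_m$-torsor of trivialisations of $Q|_{p_1}$. Let $M\subset S$ be the preimage of the zero section of $J$. Then $S$ and $M$ are smooth over $\overline{\mathcal M}_{g,n}$. The substack $M$ has codimension $g$ and is framed by its normal bundle $R^1\pi_*\mathcal O$. Over $M$ the bundle $Q$ is canonically trivial, so $f^*N=\omega$.

Write $q:M\to\overline{\mathcal M}_{g,n}$ for the projection.

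**Lemma 4.** *The map $q^*$ is injective on Chow groups.*

*Proof.* Let $M'$ be the open set of pairs of generating tuples in the vector bundle
$$\pi_*(\omega\otimes\omega_{\log}^\kappa)^{\ell+1}\oplus\pi_*(\omega_{\log}^\kappa)^{\ell+1}$$
over $\overline{\mathcal M}_{g,n}$. Its complement has codimension at least $\ell>3g-3+n$. By homotopy invariance and excision, pull-back to $M'$ is injective. A pair of generating tuples defines a map $f$ with $Q=\mathcal O$. So $M'\to\overline{\mathcal M}_{g,n}$ factors through $q$. ∎

### 4.2. Spaces of sections

Let $V\to S$ be the stack of sections $\eta\in H^0(C,\omega\otimes Q)$. It does not depend on $r$.

Let $S^{1/r}\to S$ be the stack of roots
$$L^r\cong\omega\otimes Q\,\big(-\textstyle\sum\bar a_ip_i\big)$$
on twisted curves, as in §2.2. It is smooth: the stack of twisted curves is smooth, $S\to\overline{\mathcal M}_{g,n}$ is smooth, and taking roots is étale. Its restriction to $M$ is
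$$M^{1/r}=M\times_{\overline{\mathcal M}_{g,n}}\overline{\mathcal M}{}^{1/r},$$
which is smooth of codimension $g$.

On $S^{1/r}$, write $R\pi_*L=[d:F^0\to F^1]$. Let $U$ be the total space of $F^0$. The stack $V_r$ of sections $s\in H^0(L)$ is the zero scheme of $d$ in $U$, framed by $F^1$. Put $[V_r]^{\rm vir}=V_r^![U]$, and define
$$\varphi:V_r\to V,\qquad(L,s)\mapsto s^r.$$

Let $X$ be the projective completion of the total space $X^\circ$ of $N$, and let $D\cong Y$ be its zero section. View $\beta$ as a class on $D$, so that $D\cdot\beta=2g-2$. A stable map to $X^\circ$ is a stable map $f$ to $Y$ together with a section of $f^*N$. This gives a smooth morphism
$$j:V\to\overline{\mathcal M}_{g,n}(X,\beta),$$
which is a $\mathbb G_m$-torsor over an open substack.

**Lemma 5.** *The map $\varphi$ is the base change of $\tau$ along $j$. In particular it is proper, and*
$$\varphi_*[V_r]^{\rm vir}=j^*\tau_*[\mathcal K_r]^{\rm vir}.$$

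*Proof.* The root stack $X^\circ_{D,r}$ is the total space of the universal root of $N$ over the gerbe of $r$-th roots of $N$ on $Y$. A twisted map to it lying over $f$ is therefore a faithful root $\mathcal L$ of $f^*N$ together with a section of $\mathcal L$.

The age of $\mathcal L$ at $p_i$ is $\bar a_i/r$. Removing the stack structure at the markings identifies such roots with roots $L$ of $f^*N(-\sum\bar a_ip_i)$, and $R\pi_*\mathcal L=R\pi_*L$. This identifies the fibre product with $V_r$.

The pulled-back tangent bundle of $X^\circ_{D,r}$ is an extension of $f^*T_Y$ by $\mathcal L$. On $P$, the Euler sequence gives $H^1(f^*T_Y)=0$. So the map to the gerbe is unobstructed, and the virtual class is the one defined by $R\pi_*L$ relative to the smooth stack $S^{1/r}$. This is $V_r^![U]$. Finally, flat pull-back commutes with proper push-forward. ∎

### 4.3. An operator independent of r

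The restriction $V|_M$ is the total space of the Hodge bundle. It is framed in $V$ by $R^1\pi_*\mathcal O$. On it, this bundle has the cosection
$$\sigma_2(v)=\operatorname{tr}(\eta\,v).$$
By Serre duality, $\sigma_2$ vanishes exactly on the zero section $M\subset V|_M$.

**Lemma 6.** *Consider an arc in $S$, with central curve $C$, lying in $M$ modulo $u^k$. Let $v_2\in H^1(C,\mathcal O)$ be its $k$-th coefficient. Let $\eta$ be a section of $\omega\otimes Q$ modulo $u^k$, with value $\eta_0$ at $u=0$. Then the obstruction to extending $\eta$ modulo $u^{k+1}$ is*
$$\pm\eta_0v_2\in H^1(C,\omega),$$
*with a sign that depends only on conventions.*

*Proof.* The bundle $Q$ is trivialised modulo $u^k$. Lift this trivialisation to local frames $e_\mu$ modulo $u^{k+1}$, and write $e_\mu=(1+u^kb_{\mu\nu})e_\nu$. The cocycle $b$ represents $\pm v_2$, by the identification of the Lie algebra of $J$ with $H^1(\mathcal O)$.

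Using the trivialisation, regard $\eta$ as a section of $\omega$ modulo $u^k$. The Hodge bundle is locally free and commutes with base change. So $\eta$ extends to a section $\eta'$ of $\omega$ modulo $u^{k+1}$. The sections $\eta'\otimes e_\mu$ are local extensions of $\eta$ as a section of $\omega\otimes Q$. Their differences are $u^k\eta_0b_{\mu\nu}$. ∎

For an arc in $V$ the section does extend, so $\sigma_2(v_2)=0$. By $(*)$ we obtain a linear map
$$\mathsf G=M^!_{\sigma_2}:A_i(V)\to A_{i-g}(M),$$
which does not depend on $r$.

**Proposition 7.** $\quad q^*\epsilon_*c^r=\mathsf G\big(\varphi_*[V_r]^{\rm vir}\big).$

*Proof.* We apply Lemma 3 to $U$. Take $Z_1=V_r$, framed by $F^1$, and $Z_2=U|_M$, framed by $R^1\pi_*\mathcal O$. Their intersection $Z=V_r|_M$ is the pull-back under $q$ of the stack of sections in §2.2. On $Z$ we have the cosection $\sigma_1$ of (1) and the cosection $\varphi^*\sigma_2$. Both vanish exactly where $s=0$, that is, on $M^{1/r}$.

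To check (3), take an arc in $U$ lying in $Z$ modulo $u^k$, with coefficients $v_1,v_2$. It gives a section $s$ of $L$ modulo $u^k$, with central value $s_0$. The complex $F^0\to F^1$ computes cohomology after any base change. So the obstruction to extending $s$ modulo $u^{k+1}$ is $[v_1]\in H^1(L)$.

Choose local extensions $s_\mu$, and write $s_\mu-s_\nu=u^kc_{\mu\nu}$. Then
$$s_\mu^r-s_\nu^r=u^k\,r\,s_0^{r-1}c_{\mu\nu}\pmod{u^{k+1}}.$$
Thus the obstruction to extending $s^r$ as a section of $\omega\otimes Q$ is $r\,s_0^{r-1}[v_1]$. By Lemma 6 it is also $\pm s_0^rv_2$. Taking traces gives
$$\sigma_1(v_1)=\pm(\varphi^*\sigma_2)(v_2).$$
Changing the sign of a cosection does not change its Gysin map, so Lemma 3 applies.

Since $Z_2$ is smooth of codimension $g$ in $U$, we have $Z_2^![U]=[Z_2]$. Therefore
$$(Z_2)^!_{\varphi^*\sigma_2}[V_r]^{\rm vir}=(Z_1)^!_{\sigma_1}[Z_2]\quad\text{in }A_*(M^{1/r}).$$
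The right side is the flat pull-back of $c^r$. Push both sides forward to $M$. The right side becomes $q^*\epsilon_*c^r$. The left side becomes $\mathsf G(\varphi_*[V_r]^{\rm vir})$, because $\varphi$ is proper. ∎

Combining (2), Lemma 5 and Proposition 7 gives the main formula:
$$q^*\,\mathsf W_g(a;r)=(-1)^{g-1+m}\;\mathsf G\,j^*\big(r^m\,\tau_*[\mathcal K_r]^{\rm vir}\big).\tag{4}$$

By Theorem FWY, the right side is polynomial for large $r$. Its coefficients lie in the image of $q^*$, by interpolation. Lemma 4 now proves the polynomiality statements in Theorems 1 and 2.

## 5. The constant term: proof of Theorem 1

Assume $m=0$. Let $R\to V$ be the base change of $\tau^{\rm rel}$ along $j$. Its image $T\subset V$ is closed. The relative virtual class pulls back to $R$ and pushes forward to a class
$$\alpha\in A_{\dim M+1}(T).$$
Here the virtual dimension is $\dim S+1-g=\dim M+1$.

Regard $M$ as the zero section of $V|_M$, and put
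$$\xi=M^!_{\sigma_2}\alpha\in A_{\dim M-(g-1)}(T\cap M).$$
By (4) and Theorem FWY, the image of $(-1)^{g-1}\xi$ in $A_*(M)$ is $q^*\mathsf W_g(a;0)$. By Lemma 4, it suffices to prove
$$\xi=-q^*[\overline{\mathcal H}_g(a)].\tag{5}$$

**Step 1: points of $T$.** *Let $(C,f,\eta)$ be a point of $T$. On the normalisation of $C$ there is a meromorphic section of $f^*N$, nonzero on every component, with:*

- *order $a_i$ at $p_i$;*
- *opposite orders at the two branches of each node;*
- *no other zeros or poles.*

*If $C$ is smooth and $\eta\neq0$, this section can be taken to be $\eta$.*

Choose a relative stable map $\widetilde C\to X[l]$ over the given point, where $X[l]$ is an expansion of $X$. Each component of $X[l]$ is a projective completion of $N$. It carries a tautological rational section of $N$, with a simple zero along the zero section and a simple pole along the infinity section. The curve avoids the infinity section of the original component $X$.

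Pull these sections back to the normalisation of $\widetilde C$. The three conditions hold there, because the contact orders are $a_i$ at the markings and match at the nodes.

The curve $C$ is obtained by successively contracting rational components with at most two special points. On each of them $f^*N$ is trivial, so the orders at its special points sum to zero. Each contraction therefore preserves the three conditions. If $C$ is smooth and $\eta\ne0$, then $C$ maps to the original component $X$, where the pulled-back section is $\eta$.

**Step 2: singular curves.** *The part of $T\cap M$ lying over singular curves has codimension at least $g$ in $M$.*

This is the dimension count of Farkas and Pandharipande [FP]. On $M$ we have $f^*N=\omega$. Step 1 thus gives a nonzero meromorphic differential on each normalised component, with zeros and poles only at special points. Its orders at the two branches of a node sum to $-2$. If there is a node, at least one component therefore has a pole.

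Fix a dual graph with $e\ge1$ edges and $v$ vertices, of genera $g_1,\dots,g_v$. Fix also the orders at the nodes. By §2.4, the corresponding locus in $\overline{\mathcal M}_{g,n}$ has codimension at least
$$e+\sum_{i=1}^v g_i-(v-1)=g.$$
There are countably many choices of graph and orders. A complex variety is not a countable union of subvarieties of smaller dimension. Since $q$ is smooth, the claim follows.

**Step 3: the class $\alpha$ over smooth curves.** In this step and the next, restrict all stacks to smooth curves.

Let $\Xi\subset S$ be the preimage of the section $\mathcal O(\sum a_ip_i)\otimes\omega^{-1}$ of $J$. Since $S\to J$ is smooth, $\Xi$ is smooth of codimension $g$. On $\Xi$, the bundle $\omega\otimes Q(-\sum a_ip_i)$ is trivial on each curve. Its sections form a line bundle $\Lambda\to\Xi$. The total space $\Lambda$ is a smooth closed substack of $V$, of dimension $\dim M+1$.

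Step 1 gives $T\subset\Lambda$. We claim that $\alpha=[\Lambda]$. Since $\alpha$ has the dimension of $\Lambda$, it is enough to check this on the dense open set $\eta\ne0$.

Over this set, a relative stable map has unexpanded target. Indeed, any extra components would form rational trees in fibres over $Y$, each tree containing at most one marking. Stability forces each tree to be a chain of covers of fibres, totally ramified at the two ends. A component of the expansion would then contain only such covers, which stability excludes.

So over this set $R$ parametrises sections $\eta$ with divisor exactly $\sum a_ip_i$. That is, $R$ is the complement of the zero section in $\Lambda$. It is smooth of the expected dimension, so its virtual class is its fundamental class. This proves $\alpha=[\Lambda]$, and hence also $T=\Lambda$.

**Step 4: the excess calculation.** As schemes,
$$\Xi\cap M=q^{-1}\mathcal H_g(a)=:H.$$
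By §2.4, $H$ is smooth of codimension $g-1$ in $M$. Since $\dim\Xi=\dim M$, it also has codimension $g-1$ in $\Xi$. Therefore $\operatorname{sp}[\Lambda]=[K]$, where $K$ is the normal bundle of $\Lambda|_H$ in $\Lambda$. It is a subbundle of rank $g-1$ in $R^1\pi_*\mathcal O$, and it is killed by $\sigma_2$.

Locally on $\Lambda|_H$, write $\eta=x\eta_1$. Here $x$ is the fibre coordinate and $\eta_1$ is a nowhere vanishing section of the Hodge bundle. Then $\sigma_2(v)=x\operatorname{tr}(\eta_1v)$. So $\sigma_2$ maps onto the ideal $(x)$ of the zero section $H\subset\Lambda|_H$. Its kernel is a subbundle of rank $g-1$, hence equals $K$. By (G3),
$$M^!_{\sigma_2}[\Lambda]=0^!_{\sigma_2}[K]=-[H].$$

**Conclusion.** By Steps 2 and 3, $T\cap M$ is the union of the closure of $H$ and a closed set of codimension at least $g$. The class $\xi$ has codimension $g-1$ in $M$. It is therefore a linear combination of the components of the closure of $H$. By Step 4, every coefficient is $-1$. Since $q$ is smooth, this is (5), and Theorem 1 is proved. ∎

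## 6. Poles: proof of Theorem 2

Polynomiality was proved in §4. To find the constant term we use two gluing formulas in cohomology, both for a separating node.

Witten's classes form a cohomological field theory [CLL, PPZ], so
$$\mathrm{gl}^*W^r_{g_1+g_2}(b',b'')=\sum_{x+y=r-2}W^r_{g_1}(b',x)\otimes W^r_{g_2}(y,b'').$$
For the strata, [BRZ, Proposition 1.8] gives
$$\mathrm{gl}^*[\overline{\mathcal H}{}^{\rm res}_{g_1+g_2}(b',b'')]=\sum_{\substack{x+y=-2\\x\ne-1}}[\overline{\mathcal H}{}^{\rm res}_{g_1}(b',x)]\otimes[\overline{\mathcal H}{}^{\rm res}_{g_2}(y,b'')].$$

We argue by induction on $m$, for all genera at once. The case $m=0$ is Theorem 1. Suppose $a_n\le-2$, and put
$$b=-2-a_n\ge0,\qquad h=b+1,\qquad a'=(a_1,\dots,a_{n-1},b).$$
Then $a'$ has sum $2(g+h)-2$ and has $m-1$ negative entries. Consider the map
$$\mathrm{gl}:\overline{\mathcal M}_{g,n}\times\overline{\mathcal M}_{h,2}\to\overline{\mathcal M}_{g+h,n}$$
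that glues at $p_n$.

The class $W^r_{h,2}(y,b)$ vanishes unless $y+b\equiv2h-2\pmod r$, which forces $y=b$. Only $y=b$ contributes to the second gluing formula as well. The powers of $r$ match, because
$$(g+h-1)+(m-1)=(g-1+m)+(h-1).$$
Hence
$$\mathrm{gl}^*\mathsf W_{g+h}(a';r)=\mathsf W_g(a;r)\otimes\mathsf W_h((b,b);r).$$

Set $r=0$. Apply the induction hypothesis and the second gluing formula on the left, and Theorem 1 on the right. This gives
$$(-1)^{g+h}\,[\overline{\mathcal H}{}^{\rm res}_g(a)]\otimes[\overline{\mathcal H}_h(b,b)]=(-1)^h\,\mathsf W_g(a;0)\otimes[\overline{\mathcal H}_h(b,b)].$$

The stratum $\mathcal H_h(b,b)$ is nonempty. It contains any double cover of $\mathbb P^1$ of genus $h$, marked at two distinct conjugate points. Since $\overline{\mathcal M}_{h,2}$ has a projective coarse space, the class $[\overline{\mathcal H}_h(b,b)]$ is nonzero. By the Künneth formula we may cancel it, and Theorem 2 follows. ∎

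## 7. Generalised Kontsevich graphs and strata

Let $F^{[r]}_{g,n}(z_1,\dots,z_n)$ be the following sum over connected ribbon graphs $G$ of genus $g$, with $n$ labelled faces and vertex degrees between $3$ and $r+1$. Each graph is weighted by $1/|\operatorname{Aut}G|$ times a product of local factors.

- An edge between faces $i$ and $j$ contributes $(z_i-z_j)/(z_i^r-z_j^r)$, read as $1/(rz_i^{r-1})$ if $i=j$.
- A vertex of degree $k$ contributes $-h_{r+1-k}$, where $h_s$ is the complete symmetric polynomial of degree $s$ in the variables of its $k$ corners.

These are the graphs of [BCEG] for the potential $z^{r+1}/(r+1)$, without unmarked faces. By [BCEG, §§2.1, 4.3, 4.4], the derivative $\partial_{z_1}\cdots\partial_{z_n}F^{[r]}_{g,n}$ is a Laurent polynomial. Its coefficient of $\prod_i z_i^{-(rd_i+\bar a_i+2)}$ is
$$K_{a,d}(r)=(-r)^{g-1+n}\prod_{i=1}^n\prod_{k=0}^{d_i}\Big(-\frac{\bar a_i+1+kr}{r}\Big)\int_{\overline{\mathcal M}_{g,n}}W^r_{g,n}(\bar a)\prod_i\psi_i^{d_i}.$$

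**Corollary 8.** *Let $\sum d_i=2g-2+n-m$. Then $r^{2g-2+n}K_{a,d}(r)$ is polynomial for large $r$, and its value at $r=0$ is*
$$(-1)^{n+m-1}\prod_{i=1}^n(a_i+1)^{d_i+1}\int_{\overline{\mathcal H}{}^{\rm res}_g(a)}\prod_i\psi_i^{d_i}.$$

*Proof.* Collecting signs and powers of $r$ gives
$$r^{2g-2+n}K_{a,d}(r)=(-1)^{g-1+n+m}\prod_{i=1}^n\prod_{k=0}^{d_i}(\bar a_i+1+kr)\int_{\overline{\mathcal M}_{g,n}}\mathsf W_g(a;r)\prod_i\psi_i^{d_i}.$$
Each $\bar a_i$ is $a_i$ or $a_i+r$. Now apply Theorem 2. ∎

Since no $a_i$ equals $-1$, these graphs determine every $\psi$-integral on every holomorphic or residueless stratum.

**A numerical check.** The known genus two one-point number [BH] is
$$\int_{\overline{\mathcal M}_{2,1}}W^r_{2,1}(2)\,\psi^3=\frac{(r-1)(r-3)(2r+1)}{5760\,r}.$$
Multiplying by $r$ and setting $r=0$ gives $1/1920$. The stratum $\overline{\mathcal H}_2(2)$ is the Weierstrass divisor, of class $3\psi-\lambda-\delta_1$. Its intersection with $\psi^3$ is $3/1152-1/480=1/1920$, as Theorem 1 requires.
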